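\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{obs}[theo]{Observation}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ar}{\operatorname{Ar}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\sfL}{\mathsf L}

\title{Integrable measure equivalence rigidity of\\ non-geometric $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
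Let $M$ be a closed orientable irreducible $3$-manifold which carries none of Thurston's eight geometries. We prove that a finitely generated group which is $L^1$-measure equivalent to $\pi_1(M)$ is, up to a finite kernel and a finite-index subgroup, the fundamental group of a manifold of the same kind, and that the geometric decomposition is preserved. This is a measured counterpart of the quasi-isometric rigidity theorem of Kapovich and Leeb.

It follows that every group which is $L^1$-measure equivalent to a closed graph manifold group is quasi-isometric to it. Integrability cannot be dropped: we exhibit a closed graph manifold whose fundamental group is orbit equivalent to a finitely presented group containing $\Z^4$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background, history and motivation}

Following Gromov \cite{Gro}, two countable groups are \emph{measure equivalent} if they have commuting free measure-preserving actions on a standard measure space, each with a fundamental domain of finite positive measure. Lattices in higher rank simple Lie groups \cite{Fur} and mapping class groups \cite{Kid1} are rigid for this relation. In low dimensions it is often very coarse: it identifies all infinite amenable groups \cite{OW}, and it does not distinguish surface groups from free groups. Bader, Furman and Sauer \cite{BFS} showed that much geometry is recovered if the word length of the associated cocycles is required to be integrable. The resulting relation is called \emph{integrable}, or \emph{$L^1$-measure equivalence}.

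Fundamental groups of $3$-manifolds are a basic test case for any such relation. Their quasi-isometric rigidity is by now understood, see \cite{HL} and the references therein. A central step was the theorem of Kapovich and Leeb \cite{KL1} that quasi-isometries preserve the geometric decomposition, from which they deduced that a group quasi-isometric to a non-geometric Haken manifold group is virtually a $3$-manifold group, modulo a finite normal subgroup.

On the measured side, the results we know of concern manifolds that carry a geometry. A finitely generated group which is $L^1$-measure equivalent to a hyperbolic $3$-manifold group is a lattice in $\Isom(\Hy^3)$, up to a finite kernel \cite{BFS}. Euclidean and Nil manifolds are covered by the work of Austin and Bowen on polynomial growth \cite{Aus}. Das and Tessera \cite{DT} separated the geometries $\Hy^2\times\R$ and $\widetilde{\mathrm{SL}}_2(\R)$. For Sol rigidity fails, since its lattices are $L^1$-measure equivalent to lamplighter groups \cite{DKT}. This leaves the irreducible manifolds whose geometric decomposition is non-trivial. We call these \emph{non-geometric}, and they are the subject of this paper.

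\subsection{Rigidity of non-geometric manifolds}

Our main result answers the rigidity question for all closed non-geometric manifolds.

\begin{theointro}\label{theo:main}
Let $M$ be a closed orientable irreducible non-geometric $3$-manifold, and let $H$ be a finitely generated group which is $L^1$-measure equivalent to $\pi_1(M)$.

Then $H$ has a finite normal subgroup $W$ such that some finite-index subgroup of $H/W$ is the fundamental group of a closed orientable irreducible non-geometric $3$-manifold $N$.

Moreover, the hyperbolic pieces of $M$ and of $N$ represent the same commensurability classes, and $N$ has a Seifert piece if and only if $M$ has one.
\end{theointro}

No assumption is made on the torsion of $H$. This differs from the case of right-angled Artin groups, where the rigidity theorem of Horbez and Huang \cite{HH} assumes a bound on the order of finite subgroups.

The theorem cannot be proved one piece at a time. The group of a Seifert piece is virtually the product of a free group with $\Z$, and is not rigid in any sense: its finite-index subgroups do not even remember the surface underlying the free factor. This surface has to be recovered from the way the neighbouring pieces are attached.

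\subsection{Consequences and the role of integrability}

A \emph{graph manifold} is a non-geometric manifold all of whose pieces are Seifert fibred. Behrstock and Neumann \cite{BN} proved that the fundamental groups of any two closed graph manifolds are quasi-isometric. Together with Theorem~\ref{theo:main}, this gives the following.

\begin{corintro}
A finitely generated group which is $L^1$-measure equivalent to the fundamental group of a closed graph manifold is quasi-isometric to it.
\end{corintro}

Both statements are false for plain measure equivalence.

\begin{theointro}\label{theo:flex}
There is a closed graph manifold whose fundamental group is orbit equivalent, hence measure equivalent, to a finitely presented group containing $\Z^4$.
\end{theointro}

We do not determine which manifolds $N$ occur in Theorem~\ref{theo:main} for a given $M$, and we do not treat manifolds with boundary.

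\subsection{Discussion of the proof of the main theorem}

Let $G=\pi_1(M)$, and let $T$ be the Bass--Serre tree of the geometric decomposition. We follow the scheme of Furman \cite{Fur}, in the form given by Kida \cite{Kid2} and Bader--Furman--Sauer \cite{BFS}: one first understands the couplings of $G$ with itself, and then deduces an action of $H$.

\medskip\noindent\textbf{Step 1: Self-couplings act on $T$.} We show that every vertex group of one copy of $G$ measurably fixes a vertex of the tree of the other copy. For Seifert pieces this is an amenability argument in the style of Adams \cite{Ada}. For hyperbolic pieces we prove that the first $L^1$-cohomology of a cusped hyperbolic $3$-manifold group vanishes for all actions that factor onto the sphere at infinity.

\medskip\noindent\textbf{Step 2: Self-couplings preserve the structure of each piece.} The edges at a vertex of $T$ are the cusps of the corresponding piece, so they form a dense subset of a circle or of a $2$-sphere. At a hyperbolic vertex, the conformal structure is preserved by \cite{BFS}. At a Seifert vertex we need a new statement, which is the heart of the paper.

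\medskip\noindent\textbf{Key property.} An integrable coupling between two cusped surface groups which sends cusps to cusps preserves or reverses their cyclic order.

\medskip\noindent Bader, Furman and Sauer proved an analogous statement for closed surfaces, by showing that an Euler number is maximal. We also compute an Euler number. Their use of cocompactness is replaced by a degree argument along the boundary lines, followed by a mass transport of signed areas.

\medskip\noindent\textbf{Step 3: Reconstruction of a manifold.} At this point $H$ acts on $T$, and we restrict the coupling to stabilizers. Seifert vertex stabilizers act on their circles as convergence groups, and the pieces can be glued into an orbifold with fundamental group $H/W$. This orbifold might have boundary. A second application of the key property shows that it does not.

\subsection{Structure of the paper}

Sections~\ref{sec:prelim} and~\ref{sec:me} collect facts on $3$-manifold groups and on couplings. Steps~1, 2 and~3 are carried out in Sections~\ref{sec:tree}, \ref{sec:order} and~\ref{sec:proof} respectively. Theorem~\ref{theo:flex} is proved in Section~\ref{sec:flex}.

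\section{Preliminaries on the geometry of $3$-manifold groups}\label{sec:prelim}

\subsection{The tree of the geometric decomposition}

We refer to \cite{AFW} for background. Consider a compact orientable irreducible non-geometric $3$-manifold with empty or toral boundary. We say that it is in \emph{standard form} if its geometric decomposition is along tori, and every Seifert piece is the product of a circle with an orientable surface of negative Euler characteristic. Every such manifold has a finite cover in standard form.

Passing to a finite-index subgroup does not change the $L^1$-measure equivalence class. So from now on $M$ is closed and in standard form, $G=\pi_1(M)$, and $T$ is the Bass--Serre tree. The group $G$ is torsion-free, and acts on $T$ without inversions and with finite quotient. Each vertex has a \emph{type}, Seifert or hyperbolic.

For a vertex $v$, let $Z_v$ be the centre of the stabilizer $G_v$. It is infinite cyclic if $v$ is Seifert, and trivial if $v$ is hyperbolic. We realize $F_v=G_v/Z_v$ as a torsion-free non-uniform lattice in $\Isom^+(\Hy^2)$ or $\Isom^+(\Hy^3)$, equivariantly in $v$. Let $S_v$ be the circle or sphere at infinity, and let $P_v\subseteq S_v$ be the dense set of parabolic points. Since $M$ is closed, $P_v$ is $G_v$-equivariantly identified with the set of edges at $v$. We will use the following facts.
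\begin{enumerate}
\item[(T1)] Edge stabilizers are isomorphic to $\Z^2$, and vertex stabilizers are non-amenable. The common stabilizer of two distinct edges at $v$ is $Z_v$.
\item[(T2)] If $v,w$ are adjacent then $Z_v\cap Z_w=\{1\}$. Hence segments of length $3$ have trivial pointwise stabilizer.
\item[(T3)] If $e\in P_v$, then $G_e$ preserves no non-zero finite measure on $S_v\setminus\{e\}$, because it acts there through an infinite discrete group of translations. Consequently, the only vertices with a finite $G_e$-orbit are the endpoints of $e$, and the only vertex with a finite $G_v$-orbit is $v$.
\end{enumerate}

Fix a $G$-invariant orientation of the edges of $T$. The circumcentre of a non-empty bounded set of vertices is a vertex or the midpoint of an edge. We define the \emph{centre} of the set to be this vertex, or the origin of this edge. It depends $G$-equivariantly on the set.

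\subsection{Retractions onto vertex groups}

Finitely generated groups are given left-invariant word metrics. The next lemma allows boundary, as this will be needed at the very end of the proof.

\begin{lemma}\label{lem:retract}
Let $A$ be the fundamental group of a manifold in standard form, possibly with boundary, and let $v$ be a vertex of its Bass--Serre tree. Then there is an $A_v$-equivariant Lipschitz map $r:A\to A_v$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{KL2}, the universal cover is bi-Lipschitz to that of a non-positively curved manifold, by a map that respects the decomposition. So every edge group $A_e\cong\Z^2$ is undistorted. A coordinate $\lambda:A_e\to\Z$ is therefore $L$-Lipschitz for the metric $d$ of $A$, for some integer $L$. The formula $g\mapsto\min_{a\in A_e}(\lambda(a)+L\,d(a,g))$ defines an $A_e$-equivariant Lipschitz extension of $\lambda$ to $A$. Doing this for both coordinates gives an equivariant Lipschitz map $r_e:A\to A_e$.

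Let $e_1,\dots,e_m$ represent the $A_v$-orbits of edges at $v$. Put $r(g)=g$ if $gv=v$. Otherwise the first edge of $[v,gv]$ is $ke_i$ for some $k\in A_v$, and we put $r(g)=k\,r_{e_i}(k^{-1}g)$. This is well defined and $A_v$-equivariant.

Let $s$ be a generator of $A$. If $[v,gv]$ and $[v,gsv]$ have the same first edge, then $d(r(g),r(gs))$ is bounded in terms of the $r_{e_i}$. If not, then $g^{-1}v\in[v,sv]$, so $g$ lies in one of finitely many cosets $A_vt$. By equivariance, $d(r(g),r(gs))$ then takes only finitely many values.
\end{proof}

\section{Measure equivalence couplings}\label{sec:me}

\subsection{Definitions and two general principles}

Measure spaces are standard and $\sigma$-finite, maps are measurable, and identities hold almost everywhere. Suppose a countable group $A$ acts freely on $(\Omega,\mu)$, preserving $\mu$, with a fundamental domain. We then write $\Omega/A$ for the quotient, equipped with the measure of a fundamental domain.

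A \emph{coupling} between $A$ and $B$ is a non-zero measure space $\Omega$ with commuting actions of this kind, such that $\Omega/A$ and $\Omega/B$ have finite measure. If $A$ is finitely generated, we say that $\Omega$ is \emph{integrable towards $A$} if there is an $A$-equivariant map $p:\Omega\to A$ such that
\begin{equation}\label{eq:int}
\int_{\Omega/A}d\big(p(\omega),p(b\omega)\big)\,d\mu(\omega)<\infty\qquad\text{for all }b\in B.
\end{equation}
This says that the cocycle associated to the fundamental domain $p^{-1}(1)$ is integrable. The coupling is \emph{integrable} if it is integrable towards both groups, and the groups are then \emph{$L^1$-measure equivalent}. These conditions are inherited by finite-index subgroups.

In the next two statements, $A$ and $\Lambda$ have commuting actions with fundamental domains on a non-zero measure space $E$, and $E/A$ has finite measure. Typically $\Lambda\subseteq B$, and $E$ is an $(A\times\Lambda)$-invariant subset of a coupling.

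\begin{obs}\label{obs:finite}
An $A$-invariant $\Lambda$-equivariant map from $E$ to a standard Borel $\Lambda$-space pushes the measure of $E/A$ to a non-zero finite $\Lambda$-invariant measure.
\end{obs}

\begin{lemma}\label{lem:select}
Let $I$ be a countable $A$-set, and let $s:E\to I$ be $A$-equivariant and $\Lambda$-invariant. If the stabilizers of $I$ are finite, then $\Lambda$ is finite. If they are amenable, then $\Lambda$ is amenable.
\end{lemma}

\begin{proof}
Choose $i$ such that $E_i=s^{-1}(i)$ has positive measure. This set is $(A_i\times\Lambda)$-invariant. Its translates by distinct cosets of $A_i$ are disjoint, so $A_i$ has a fundamental domain $D\subseteq E_i$ of finite measure. If $A_i$ is finite, then $E_i$ has finite measure, so $\Lambda$ is finite.

If $(C_n)$ is a right F\o lner sequence in $A_i$, the normalized indicator functions of the sets $C_nD$ are almost $\Lambda$-invariant in $L^1(E_i)$. Integrating them over the translates of a fundamental domain for $\Lambda$ gives almost invariant probability measures on $\Lambda$.
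\end{proof}

We will also use the fixed point property of amenable groups \cite[Section~4.3]{Zim}, in the following form. Suppose $A$ acts with a fundamental domain on $E$, commuting with a measure-preserving action of an amenable group $\Lambda$. If $A$ acts continuously on a compact metrizable space $K$, then there is an $A$-equivariant $\Lambda$-invariant map $E\to\Prob(K)$. Here $E/A$ may have infinite measure.

\subsection{Restricting couplings to stabilizers}

The first part of the following lemma is due to Kida \cite[Section~5]{Kid2}, see also \cite[Section~4.3]{HH}. The idea of transferring integrability to stabilizers by a projection is taken from \cite{EH} and \cite[Section~7.1]{HH}.

\begin{lemma}\label{lem:restrict}
Let $\Omega$ be a coupling between two subgroups $A,B$ of $\Aut(T)$, and let $\Phi:\Omega\to\Aut(T)$ satisfy $\Phi(ab\omega)=a\Phi(\omega)b^{-1}$. For finite tuples $x,y$ of vertices, put $\Omega_{x,y}=\{\omega\mid\Phi(\omega)x=y\}$.
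\begin{enumerate}
\item For every $x$ there is $y$ such that $\Omega_{x,y}$ has positive measure. For each such $y$, the set $\Omega_{x,y}$ is a coupling between the pointwise stabilizers $A_y$ and $B_x$.
\item If $\Omega$ is integrable towards $A$, and there is an $A_y$-equivariant Lipschitz map $r:A\to A_y$, then this coupling is integrable towards $A_y$.
\end{enumerate}
The same holds with the roles of $A$ and $B$ exchanged.
\end{lemma}

\begin{proof}
There are countably many tuples $y$, and $ab\,\Omega_{x,y}=\Omega_{bx,ay}$. So $\Omega_{x,y}/A_y$ embeds in $\Omega/A$, and $\Omega_{x,y}/B_x$ embeds in $\Omega/B$. For the second assertion, replace $p$ by $r\circ p$ in \eqref{eq:int}.
\end{proof}

\section{Action of self-couplings on the tree}\label{sec:tree}

Throughout this section, $\Sigma$ is an integrable coupling of $G$ with itself. To tell the two copies of $G$ apart, we denote the first by $G'$ and its tree by $T'$. We will establish the following statement.

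\begin{prop}\label{prop:tree}
There is a map $\theta$ from $\Sigma$ to the set of type-preserving isomorphisms $T\to T'$, such that $\theta(g'g\sigma)=g'\theta(\sigma)g^{-1}$ for all $g'\in G'$ and $g\in G$.
\end{prop}

Say that a subgroup of $G$ is \emph{elliptic} if it leaves invariant some $G'$-equivariant map $\Sigma\to VT'$. The main task is to show that vertex groups are elliptic. We fix a vertex $o\in VT'$ and a map $p:\Sigma\to G'$ as in \eqref{eq:int}, and put $u(\sigma)=p(\sigma)o$.

\subsection{Seifert vertices}

\begin{lemma}\label{lem:seifert}
If $v$ is a Seifert vertex, then $G_v$ is elliptic.
\end{lemma}

\begin{proof}
The set $\overline{T'}=VT'\cup\partial T'$ is compact and metrizable for the topology generated by half-trees. Since $Z_v$ is amenable, there is a $G'$-equivariant $Z_v$-invariant map $\lambda^0:\Sigma\to\Prob(\overline{T'})$. Put $\lambda_\sigma=\sum_{g\in G_v}c_g\lambda^0_{g\sigma}$, where the $c_g$ are positive with sum $1$. The map $\lambda$ is again equivariant and $Z_v$-invariant. In addition, the measure class of $\lambda_\sigma$ is $G_v$-invariant.

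Let $E$ be the set of all $\sigma$ such that $\lambda_\sigma$ is carried by one or two ends. We claim that $E$ is null. Otherwise, these ends form a set $\xi(\sigma)$ which is $G'$-equivariant and $G_v$-invariant. Let $\mathcal S$ be the set of oriented segments of length $3$ in $T'$, on which $G'$ acts freely by (T2). For $\xi\in\xi(\sigma)$, take the uniform measure on the first $n$ such segments along the ray $[u(\sigma),\xi)$, and let $m_n(\sigma)\in\Prob(\mathcal S)$ be the average over $\xi$. Rays to the same end merge, so $\|m_n(g\sigma)-m_n(\sigma)\|_1\to0$ for all $g\in G_v$. By dominated convergence, the $m_n$ are almost $G_v$-invariant functions of constant norm in $L^1((E\times\mathcal S)/G')$. As a $G_v$-space, $(E\times\mathcal S)/G'$ is a disjoint union of copies of $E$, so it has a fundamental domain. As in Lemma~\ref{lem:select}, it follows that $G_v$ is amenable, contradicting (T1).

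So for almost every $\sigma$, either $\lambda_\sigma(VT')>0$, or $\lambda_\sigma^{\otimes3}$ gives positive mass to triples of distinct ends. By restricting in the first case, and taking medians in the second, we get a non-zero finite measure on $VT'$. Let $x(\sigma)$ be the centre of its set of atoms of maximal mass. The map $x$ is $G'$-equivariant and $Z_v$-invariant, and so is $\sigma\mapsto x(g\sigma)$ for every $g\in G_v$.

We have $d(x(\sigma),x(g\sigma))\le2$ almost everywhere. Indeed, otherwise the initial segment of length $3$ of $[x(\sigma),x(g\sigma)]$ would contradict Lemma~\ref{lem:select}, because $Z_v$ is infinite. So the set $\{x(g\sigma)\mid g\in G_v\}$ is bounded, and its centre gives the required map.
\end{proof}

\subsection{Hyperbolic vertices}

The next statement adapts the flow argument used by Pansu \cite{Pan} to compute $L^p$-cohomology in negative curvature.

\begin{prop}\label{prop:L1}
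Let $\Lambda\subseteq\Isom^+(\Hy^3)$ be a torsion-free non-uniform lattice. Let $X$ be a measure space with a measure-preserving action of $\Lambda$ and an equivariant map $\xi:X\to\partial\Hy^3$. Let $\chi:X\to[0,1]$ be such that $\chi\circ\gamma-\chi\in L^1(X)$ for all $\gamma\in\Lambda$.

Then there is a $\Lambda$-invariant function $U:X\to[0,1]$ such that $\chi-U\in L^1(X)$.
\end{prop}

\begin{proof}
Let $\mathcal D\subseteq\Hy^3$ be a fundamental domain made of a bounded set and finitely many standard cusp sectors, and define $\delta:\Hy^3\to\Lambda$ by $q\in\delta(q)\mathcal D$. The function $\chi_1(x,q)=\chi(\delta(q)^{-1}x)$ is $\Lambda$-invariant, so it is defined on $\mathcal X=(X\times\Hy^3)/\Lambda\cong X\times\mathcal D$. There is $C$ such that $\|\chi\circ\gamma-\chi\|_1\le C|\gamma|$ for all $\gamma$. Therefore
\[
\int_{\mathcal X}\int_{B(q,1)}|\chi_1(x,q')-\chi_1(x,q)|\,dq'\le C\int_{\mathcal D}\int_{B(q,1)}|\delta(q')|\,dq'\,dq.
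\]
The right-hand side is finite, as observed by Shalom \cite{Sha}: if $q$ has height $h$ in a cusp, in the upper half-space model, then $|\delta(q')|=O(h)$, and $\int_1^\infty h\cdot h^{-3}dh<\infty$. Let $\psi$ be the convolution of $\chi_1$, in the variable $q$, with a smooth radial probability density supported in the unit ball. The above bound shows that $\psi-\chi_1$ and $|\nabla\psi|$ belong to $L^1(\mathcal X)$.

For each $x$, use upper half-space coordinates $q=(z,h)$ in which $\xi(x)=\infty$. The flow $\Psi_t(x,z,h)=(x,z,e^{-t}h)$ does not depend on the choice of such coordinates, and commutes with $\Lambda$. The volume form is $h^{-3}dz\,dh$, so $\int_{\mathcal X}f\circ\Psi_t=e^{-2t}\int_{\mathcal X}f$ for $f\ge0$. Applying this to $f=|\nabla\psi|$ and integrating in $t$, we see that $\psi\circ\Psi_t$ converges almost everywhere to a function $U$, with
\[
\|\psi\circ\Psi_t-U\|_1\le\tfrac12e^{-2t}\|\nabla\psi\|_1.
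\]
The function $U$ is independent of $h$. We now show that it is independent of $z$.

For $r>0$ and a function $f$ on $\mathcal X$, put
\[
\osc_r(f)=\int_{\mathcal X}\frac1{2\pi}\int_0^{2\pi}\big|f(x,z+rhe^{i\vartheta},h)-f(x,z,h)\big|\,d\vartheta.
\]
Averaging over horospherical circles of a fixed radius is a symmetric Markov operator which commutes with $\Lambda$, so it preserves integrals over $\mathcal X$. It follows that $\osc_r(f)\le2\|f\|_1$ and $\osc_r(\psi)\le r\|\nabla\psi\|_1$. A change of variables gives
\[
\osc_1(\psi\circ\Psi_t)=e^{-2t}\osc_{e^t}(\psi)\le e^{-t}\|\nabla\psi\|_1.
\]
Letting $t\to\infty$, we get $\osc_1(U)=0$. Since $U$ is independent of $h$, this means that $U(x,z)=U(x,z')$ for almost all $x,z,z'$. So $U$ is a $\Lambda$-invariant function of $x$ alone. Finally $\mathrm{vol}(\mathcal D)\,\|\chi-U\|_{L^1(X)}=\|\chi_1-U\|_{L^1(\mathcal X)}<\infty$.
\end{proof}

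\begin{lemma}\label{lem:hyp}
If $v$ is a hyperbolic vertex, then $G_v$ is elliptic.
\end{lemma}

\begin{proof}
For an edge $e$ of $T'$, let $e^+$ be the half-tree on its terminal side. Let $X_0=(\Sigma\times ET')/G'$, with $G_v$ acting on the first factor, and put $\chi(\sigma,e)=\mathbf 1_{e^+}(u(\sigma))$. By \eqref{eq:int}, for $\gamma\in G_v$ we have
\[
\|\chi\circ\gamma-\chi\|_1=\int_{\Sigma/G'}d\big(u(\sigma),u(\gamma\sigma)\big)<\infty.
\]
The space $X_0$ is a finite union of spaces $\Sigma/G'_e$, and each $G'_e$ is amenable. So there is a $G_v$-equivariant map $\lambda:X_0\to\Prob(S_v)$. Apply Proposition~\ref{prop:L1} to $X=X_0\times S_v$, with the invariant measure $\int\delta_x\otimes\lambda_x\,dx$. Averaging the resulting function against $\lambda_x$, we obtain a $G_v$-invariant function $U$ on $X_0$ with $\chi-U\in L^1(X_0)$.

For $y\in VT'$, put $J_\sigma(y)=\sum_e|\mathbf 1_{e^+}(y)-U(\sigma,e)|$. This is finite at $y=u(\sigma)$ for almost every $\sigma$. The function $J_\sigma$ is $G'$-equivariant and $G_v$-invariant in $\sigma$, and $J_\sigma(y)+J_\sigma(y')\ge d(y,y')$. So the set $\{J_\sigma<1+\inf J_\sigma\}$ is non-empty and bounded, and we take its centre.
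\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}

\begin{proof}
For every $v\in VT$, Lemmas~\ref{lem:seifert} and~\ref{lem:hyp} give a $G'$-equivariant $G_v$-invariant map $\sigma\mapsto\theta(\sigma)v$ with values in $VT'$. This map is unique. Indeed, where two such maps differ, the first edge between them would contradict Lemma~\ref{lem:select}, in view of (T1). Uniqueness implies that $\theta(g'g\sigma)=g'\theta(\sigma)g^{-1}$. Exchanging the two copies of $G$, we also get equivariant maps $\theta'(\sigma):VT'\to VT$.

The map $\sigma\mapsto\theta'(\sigma)\theta(\sigma)v$ is $G'$-invariant and $G_v$-equivariant. By Observation~\ref{obs:finite} and (T3), it is constant equal to $v$. By symmetry, $\theta(\sigma)$ is a bijection with inverse $\theta'(\sigma)$.

Let $e=[v,w]$ be an edge of $T$, and let $x(\sigma)$ be the neighbour of $\theta(\sigma)v$ in the direction of $\theta(\sigma)w$. The map $\sigma\mapsto\theta(\sigma)^{-1}x(\sigma)$ is $G'$-invariant and $G_e$-equivariant, so it takes values in $\{v,w\}$ by (T3). It never equals $v$, hence $x(\sigma)=\theta(\sigma)w$. So $\theta(\sigma)$ preserves adjacency, and so does its inverse.

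Finally, suppose that $v$ is Seifert and $\theta(\sigma)v$ is hyperbolic on a set of positive measure. The image under $\theta(\sigma)$ of a pair of distinct edges at $v$ is $Z_v$-invariant, and has trivial stabilizer in $G'$. This contradicts Lemma~\ref{lem:select}. The opposite case is symmetric.
\end{proof}

\section{Controlling the cyclic orders}\label{sec:order}

Let $\sfL$ be the group of all type-preserving automorphisms $f$ of $T$ with the following property: for every vertex $v$, the bijection $P_v\to P_{fv}$ induced by $f$ extends to a homeomorphism $S_v\to S_{fv}$, which is a M\"obius map if $v$ is hyperbolic. We allow maps that reverse the orientation. At a Seifert vertex, the condition just means that the cyclic order is preserved or reversed. The group $\sfL$ is closed in $\Aut(T)$ and contains $G$. This section refines Proposition~\ref{prop:tree} as follows.

\begin{theo}\label{theo:taut}
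For every integrable coupling $\Sigma$ of $G$ with itself, there is a map $\theta:\Sigma\to\sfL$ such that $\theta((g_1,g_2)\sigma)=g_1\theta(\sigma)g_2^{-1}$.
\end{theo}

\subsection{Integrable couplings of cusped surface groups}

Here is the key property from the introduction. We do not assume that $\Xi/F$ has finite measure, nor that the maps $\varphi_\xi$ are onto. Both will come out of the proof.

\begin{prop}\label{prop:order}
Let $F,F'\subseteq\Isom^+(\Hy^2)$ be torsion-free non-uniform lattices, with sets of parabolic points $P,P'$. Let $(\Xi,\nu)$ be a non-zero measure space with commuting measure-preserving actions of $F$ and $F'$. Assume that
\begin{enumerate}
\item there is an $F'$-equivariant map $p:\Xi\to F'$ such that $\nu(\Xi/F')<\infty$ and $\int_{\Xi/F'}d(p(\xi),p(g\xi))<\infty$ for all $g\in F$;
\item there are injections $\varphi_\xi:P\to P'$, measurable in $\xi$, such that $\varphi_{g'g\xi}=g'\varphi_\xi g^{-1}$.
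\end{enumerate}
Then almost every $\varphi_\xi$ is a bijection which preserves or reverses the cyclic order.
\end{prop}

We first set up the proof. Enumerate the triples of distinct points of $P'$, and pull back by $\varphi_\xi$ the first one that lies in $\varphi_\xi(P)$. This is an equivariant map from $\Xi$ to a countable free $F$-set. So $F$ acts freely on $\Xi$, with a fundamental domain.

Choose an $F$-invariant ideal triangulation of $\Hy^2$ with vertex set $P$, and let $n$ be the number of orbits of triangles. Let $Y$ be the dual tree, and $\vec E$ its set of oriented edges. An edge $e\in\vec E$ has an origin $o(e)$ and a reverse $\bar e$. It crosses a side of the triangulation, whose left and right endpoints we denote by $l(e)$ and $r(e)$. For $a\in P$, the edges with $l(e)=a$ form an oriented line $L_a\subseteq Y$. Define $n',Y',\vec E',L'_x$ similarly for $F'$, and place the vertices of $Y'$ at the centres of their triangles.

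Fix a vertex $o'$ of $Y'$, and representatives $t_1,\dots,t_n$ for the orbits of vertices of $Y$. Define $f_\xi:VY\to VY'$ by $f_\xi(gt_j)=p(g^{-1}\xi)o'$, so that $f_{g'g\xi}=g'f_\xi g^{-1}$. Extend $f_\xi$ by sending edges to geodesic paths. Let $N_\xi(e,e')\in\{0,\pm1\}$ be the algebraic number of times that $f_\xi(e)$ runs through $e'\in\vec E'$.

Let $k(\xi,e,e')$ be an $(F\times F')$-invariant function which is non-negative, or absolutely integrable on the quotient. Computing its integral over $(\Xi\times\vec E\times\vec E')/(F\times F')$ in two ways gives the mass transport formula
\begin{equation}\label{eq:mtp}
\int_{\Xi/F'}\sum_{e\in F\backslash\vec E}\ \sum_{e'\in\vec E'}k=\int_{\Xi/F}\ \sum_{e'\in F'\backslash\vec E'}\ \sum_{e\in\vec E}k.
\end{equation}
For $k=|N|$ the left-hand side is finite, by the first assumption. Hence, for almost every $\xi$,
\begin{equation}\label{eq:lf}
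\text{every edge of $Y'$ lies on only finitely many of the paths $f_\xi(e)$.}
\end{equation}

\begin{lemma}\label{lem:degree}
Almost every $\varphi_\xi$ is onto, and there is an invariant function $\varepsilon:\Xi\to\{\pm1\}$ such that for all $a\in P$ and $e'\in\vec E'$,
\begin{equation}\label{eq:deg}
\sum_{l(e)=a}N_\xi(e,e')=\varepsilon(\xi)\big(\mathbf 1_{l(e')=\varphi_\xi a}-\mathbf 1_{r(e')=\varphi_\xi a}\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $a\in P$, a generator $z$ of its stabilizer, and a vertex $t$ of $L_a$. Write $x=\varphi_\xi a$. By \eqref{eq:lf}, in each of its two directions the path $f_\xi(L_a)$ either stops at a vertex or converges to an end of $Y'$.

The function $D(\xi)=d(f_\xi(t),L'_{\varphi_\xi a})$ is $F'$-invariant, and $D(z^{-j}\xi)=d(f_\xi(z^jt),L'_x)$. By Poincar\'e recurrence on $\Xi/F'$, these distances are bounded along some sequence $j\to+\infty$, and along some sequence $j\to-\infty$. So each of the two limits of $f_\xi(L_a)$ is a vertex or an end of $L'_x$.

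We claim that they are the two distinct ends of $L'_x$. If this fails, we can single out a vertex of $Y'$. If one of the limits is a vertex, take it, giving priority to the forward limit. If both limits are the same end of $L'_x$, project $f_\xi(L_a)$ to $L'_x$, and take the point farthest from this end. This choice is $F'$-equivariant and $z$-invariant, and $F'$ acts freely on $VY'$. By Lemma~\ref{lem:select}, this can only happen on a null set.

The claim gives \eqref{eq:deg} with a sign $\varepsilon_\xi(x)=\pm1$ that may depend on $x$. Put $\varepsilon_\xi(x)=0$ for $x\notin\varphi_\xi(P)$, and sum over $a$, which is legitimate by \eqref{eq:lf}. The left-hand side becomes $\sum_{e\in\vec E}N_\xi(e,e')$, which vanishes since $N_\xi(\bar e,e')=-N_\xi(e,e')$. Thus $\varepsilon_\xi(l(e'))=\varepsilon_\xi(r(e'))$ for all $e'$. The $1$-skeleton of the triangulation is connected, so $\varepsilon_\xi$ is a non-zero constant on $P'$. This proves both assertions.
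\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
After restricting to an invariant subset, we may assume that $\varepsilon$ is constant. Let $\Ar(q_0,q_1,q_2)$ be the signed area of a geodesic triangle with vertices in $\Hy^2\cup\partial\Hy^2$. It is an alternating cocycle, bounded by $\pi$. For an edge $e'\in\vec E'$ going from $q$ to $q'$, and $x\in P'$, put $w(e',x)=\Ar(q,q',x)$. The cocycle identity gives
\begin{equation}\label{eq:cocycle}
\Ar(q,y,x)+\Ar(q',x,y)=w(e',x)-w(e',y)\qquad\text{for all }x,y\in P'.
\end{equation}
We drop $\xi$ from the notation, and define two functions of $e\in\vec E$ by
\[
\alpha(e)=\Ar\big(f(o(e)),\varphi\,r(e),\varphi\,l(e)\big),\qquad
\beta(e)=\frac12\sum_{e'\in\vec E'}N(e,e')\,w\big(e',\varphi\,l(e)\big).
\]
Both are integrable on $\Xi/F'$, and their integrals depend only on the $F$-orbit of $e$. Summing \eqref{eq:cocycle} along the path $f(e)$, with $x=\varphi\,l(e)$ and $y=\varphi\,r(e)$, gives
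\[
\alpha(e)+\alpha(\bar e)=\beta(e)+\beta(\bar e).
\]
Reversal permutes $F\backslash\vec E$, so $\sum_{F\backslash\vec E}\int\alpha=\sum_{F\backslash\vec E}\int\beta$. We compute each side.

Let $t$ be a triangle with vertices $a,b,c$ in counterclockwise order. Let $\ori(\varphi t)=\pm1$ be the orientation of $(\varphi a,\varphi b,\varphi c)$. The three edges of $Y$ with origin $t$ have $(r,l)$ equal to $(a,b)$, $(b,c)$ and $(c,a)$. So their values of $\alpha$ add up to $\Ar(\varphi a,\varphi b,\varphi c)=\pi\ori(\varphi t)$, and
\[
\sum_{F\backslash\vec E}\int_{\Xi/F'}\alpha=\pi\int_{\Xi/F'}\sum_{j=1}^n\ori(\varphi t_j).
\]
On the other hand, \eqref{eq:mtp} and \eqref{eq:deg} give
\[
\sum_{F\backslash\vec E}\int_{\Xi/F'}\beta=\int_{\Xi/F}\frac\varepsilon2\sum_{e'\in F'\backslash\vec E'}\Big(w(e',l(e'))-w(e',r(e'))\Big).
\]
By \eqref{eq:cocycle}, the last sum equals $2\sum_{e'\in F'\backslash\vec E'}\Ar(o(e'),r(e'),l(e'))=2\pi n'$. The integral converges absolutely, so $\nu(\Xi/F)<\infty$ and
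\begin{equation}\label{eq:euler}
\int_{\Xi/F'}\sum_{j=1}^n\ori(\varphi t_j)=\varepsilon\,n'\,\nu(\Xi/F).
\end{equation}

In particular $\Xi$ is a coupling between $F$ and $F'$. By Gaboriau's proportionality theorem \cite[Th\'eor\`eme~6.3]{Gab1}, their first $\ell^2$-Betti numbers are in the same ratio as $\nu(\Xi/F)$ and $\nu(\Xi/F')$. These Betti numbers are $n/2$ and $n'/2$, so $n'\nu(\Xi/F)=n\,\nu(\Xi/F')$. Equation~\eqref{eq:euler} now forces $\ori(\varphi t_j)=\varepsilon$ almost everywhere, for each $j$. By equivariance the same holds for every triangle.

Suppose for instance that $\varepsilon=1$. Exhaust the triangulation by ideal polygons, adding one triangle at a time. Each new vertex lies between two consecutive vertices of the previous polygon, and its image lies between their images. By induction $\varphi$ preserves the cyclic order. If $\varepsilon=-1$, it reverses it.
\end{proof}

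\subsection{Proof of Theorem~\ref{theo:taut}}

\begin{proof}
Let $\theta$ be given by Proposition~\ref{prop:tree}. Let $v,w$ be vertices such that $\Sigma_{v,w}=\{\sigma\mid\theta(\sigma)v=w\}$ has positive measure. By Lemmas~\ref{lem:retract} and~\ref{lem:restrict}, it is an integrable coupling between $G'_w$ and $G_v$.

Assume first that $v$ and $w$ are Seifert. Choose a splitting $G_v=F_v\times Z_v$, and let $\Xi=\Sigma_{v,w}/Z'_w$, with its actions of $F_v$ and $F'_w$. The group $Z'_w$ fixes all edges at $w$, so the restriction of $\theta(\sigma)$ to $P_v$ is defined on $\Xi$. Composing the integrable map $\Sigma_{v,w}\to G'_w$ with the projection to $F'_w$ gives the first assumption of Proposition~\ref{prop:order}. So this restriction preserves or reverses the cyclic order.

Assume now that $v$ and $w$ are hyperbolic. We use \cite[Theorem~D]{BFS}: given an integrable coupling between a lattice in $\Isom(\Hy^3)$ and a finitely generated group $\Lambda$, there are a homomorphism from $\Lambda$ onto a lattice, with finite kernel, and an equivariant map from the coupling to $\Isom(\Hy^3)$. For $\Lambda=G_v$, Mostow--Prasad rigidity allows us to take the given embedding as this homomorphism. We thus get M\"obius maps $m_\sigma:S_v\to S_w$ with $m_{g'g\sigma}=g'm_\sigma g^{-1}$. For $e\in P_v$, the map $\sigma\mapsto m_\sigma^{-1}\theta(\sigma)e$ is $G'_w$-invariant and $G_e$-equivariant. By Observation~\ref{obs:finite} and (T3), it is constant equal to $e$. So $m_\sigma$ extends the restriction of $\theta(\sigma)$ to $P_v$.
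\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $H$ be a finitely generated group, and let $\Omega$ be an integrable coupling between $G$ and $H$.

\subsection{An action of $H$ on the tree}

The first lemma is a case of the method of Furman \cite{Fur} and Bader--Furman--Sauer \cite{BFS}. We include its short proof.

\begin{lemma}\label{lem:rep}
There are a homomorphism $\rho:H\to\sfL$ with finite kernel, and a map $\Phi:\Omega\to\sfL$, such that $\Phi(gh\omega)=g\Phi(\omega)\rho(h)^{-1}$.
\end{lemma}

\begin{proof}
The quotient $\Sigma=(\Omega\times\Omega)/H$ by the diagonal action is a coupling of $G$ with itself. Let $p:\Omega\to G$ and $q:\Omega\to H$ be as in \eqref{eq:int}. The map $(\omega_1,\omega_2)\mapsto p(q(\omega_2)^{-1}\omega_1)$ is defined on $\Sigma$, and is equivariant for the first copy of $G$. For $g$ in the second copy, the corresponding integral \eqref{eq:int} is at most a constant times $\int_{q^{-1}(1)}|q(g\omega_2)|<\infty$. By symmetry, $\Sigma$ is integrable.

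Theorem~\ref{theo:taut} gives an $H$-invariant $(G\times G)$-equivariant map $\Theta:\Omega^2\to\sfL$. The function
\[
\Theta(\omega_1,\omega_2)\,\Theta(\omega_2,\omega_3)\,\Theta(\omega_1,\omega_3)^{-1}
\]
is defined on the quotient of $\Omega^3$ by $H$ and by the last two copies of $G$, which has finite measure. The first copy of $G$ acts on its values by conjugation. So its distribution is a finite measure on $\sfL$ which is invariant under conjugation by $G$. For such a measure, the distribution of $fv$ is $G_v$-invariant for every vertex $v$, and (T3) shows that $f=\mathrm{id}$ almost everywhere.

Fix a generic $\omega_3$ and put $\Phi(\omega)=\Theta(\omega,\omega_3)$. Then $\Phi$ is $G$-equivariant, and $\Theta(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. Since $\Theta$ is $H$-invariant, $\Phi(h\omega)^{-1}\Phi(\omega)$ is almost everywhere equal to a constant $\rho(h)$, and $\rho$ is a homomorphism. Finally $\ker\rho$ is finite by Lemma~\ref{lem:select}, applied to the image under $\Phi(\omega)$ of a segment of length $3$.
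\end{proof}

Let $W=\ker\rho$. Since $G$ is torsion-free, $\Omega/W$ is a coupling between $G$ and $H/W$, which is integrable towards $H/W$. We replace $H$ by $H/W$, and then by a subgroup of index at most $2$. \emph{From now on, $H$ is a subgroup of $\sfL$ acting on $T$ without inversions.} By Lemma~\ref{lem:restrict} and (T2), segments of length $3$ have finite stabilizers in $H$.

\begin{lemma}
The graph $H\backslash T$ is finite.
\end{lemma}

\begin{proof}
Being finitely generated, $H$ preserves a subtree $T_0$ with finite quotient. The map $\omega\mapsto\Phi(\omega)T_0$ is $H$-invariant and $G$-equivariant, so its distribution is a finite $G$-invariant measure on the set of non-empty subtrees. Every half-tree has infinitely many pairwise disjoint $G$-translates, so the subtrees contained in it form a null set. As every proper subtree lies in a half-tree, we get $T_0=T$.
\end{proof}

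\subsection{Vertex and edge stabilizers}

Given a vertex $v$, let $K_v$ be the kernel of the action of $H_v$ on $P_v$, and let $Q_v=H_v/K_v\subseteq\Homeo(S_v)$. When $w$ is a vertex and $\omega\in\Omega_{v,w}$, we denote by $\varphi_\omega:S_v\to S_w$ the homeomorphism induced by $\Phi(\omega)$. We always choose $w$ so that $\Omega_{v,w}$ has positive measure.

\begin{lemma}\label{lem:hypvertex}
If $v$ is hyperbolic, then $K_v$ is finite, and $Q_v$ is a lattice in $\Isom(\Hy^3)$ which is commensurable to a conjugate of $G_w$. Its set of parabolic points is $P_v$.
\end{lemma}

\begin{proof}
The group $K_v$ fixes two edges at $v$, so it is finite by Lemma~\ref{lem:restrict} and (T1). Only countably many M\"obius maps send $P_v$ onto $P_w$, so $\varphi_\omega$ takes some value $m$ on a set of positive measure. Every element of the double coset $G_w\,m\,Q_v$ is then taken on a set of the same measure. Both $G_w$ and $Q_v$ act freely on this double coset. Since $\Omega_{v,w}/G_w$ and $\Omega_{v,w}/H_v$ have finite measure, both have finitely many orbits. This means that $Q_v$ and $m^{-1}G_wm$ are commensurable. So the parabolic points of $Q_v$ are those of $m^{-1}(P_w)=P_v$.
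\end{proof}

\begin{lemma}\label{lem:conv}
If $v$ is Seifert, then $K_v$ is infinite, and $Q_v$ is topologically conjugate to a discrete subgroup of $\Isom(\Hy^2)$, for which all points of $P_v$ are parabolic.
\end{lemma}

\begin{proof}
We first show that the pointwise stabilizer $H_x$ of a triple $x$ of distinct edges at $v$ is equal to $K_v$. Choose $y$ such that $\Omega_{x,y}$ has positive measure. By (T1), it is a coupling between an infinite cyclic group $G_y$ and $H_x$, so $H_x$ is infinite. Given $c\in P_v$, choose $c'$ such that $\varphi_\omega c=c'$ on a subset of $\Omega_{x,y}$ of positive measure. The map $\omega\mapsto\varphi_\omega^{-1}c'$ is $G_y$-invariant and $H_x$-equivariant, so $c$ has a finite $H_x$-orbit by Observation~\ref{obs:finite}. A homeomorphism of the circle with three fixed points preserves the orientation, and fixes all its periodic points. Hence $H_x=K_v$.

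Next we show that $Q_v$ is a discrete convergence group. Let $\mathcal B$ be the Polish space of all bijections $P_v\to P_w$ that preserve or reverse the cyclic order, with the topology of pointwise convergence for the discrete topology on $P_w$. By monotonicity, convergence in $\mathcal B$ implies uniform convergence of the extensions to $S_v$. Choose a compact set $C\subseteq\mathcal B$ such that $\varphi_\omega\in C$ on more than half of a fundamental domain for $G_w$ in $\Omega_{v,w}$. Every $h\in H_v$ preserves the measure of $\Omega_{v,w}/G_w$. So there are $\omega,\omega'$ in this large subset, and $g\in G_w$, such that $gh\omega=\omega'$. On $S_v$ this reads $h=\varphi_{\omega'}^{-1}g\varphi_\omega$.

A sequence of distinct elements of $Q_v$ therefore has a subsequence of the form $h_n=\psi_n^{-1}g_n\varphi_n$, with $g_n\in F_w$, and with $\varphi_n\to\varphi$ and $\psi_n\to\psi$ in $\mathcal B$. If $g_n$ were constant along a subsequence, then $h_n(c)$ would be eventually constant along it, for every $c\in P_v$. This is impossible, since an element of $Q_v$ is determined by the images of three points of $P_v$. So, after extracting again, there are $a,b\in S_w$ such that $g_n\to a$ locally uniformly outside $b$. Then $h_n\to\psi^{-1}a$ locally uniformly outside $\varphi^{-1}b$, as required. By the theorem of Tukia, Gabai and Casson--Jungreis \cite{Tuk,Gabai,CJ}, a discrete convergence group on the circle is conjugate to a discrete subgroup of $\Isom(\Hy^2)$.

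Finally, let $e\in P_v$. We claim that no finite-index subgroup $H^0$ of $H_e$ fixes a point $b\in S_v\setminus\{e\}$. Indeed, choose $e'$ such that $\Omega_{e,e'}$ has positive measure, where we view edges as pairs of vertices. It is a coupling between $G_{e'}$ and $H^0$, on which $\omega\mapsto\varphi_\omega b$ is $H^0$-invariant and $G_{e'}$-equivariant. This contradicts Observation~\ref{obs:finite} and (T3). So the stabilizer of $e$ in $Q_v$ is infinite and does not preserve a geodesic, which means that $e$ is parabolic.
\end{proof}

\begin{lemma}\label{lem:edges}
Every edge stabilizer $H_e$ is virtually $\Z^2$. If $v$ is Seifert, then $K_v$ is virtually $\Z$ and $Q_v$ is a non-uniform lattice. If $v,v'$ are adjacent, then $K_v\cap K_{v'}$ is finite.
\end{lemma}

\begin{proof}
Let $e=[v,v']$. The group $K_v\cap K_{v'}$ fixes a segment of length $3$, so it is finite. If an endpoint of $e$ is hyperbolic, then $H_e$ is virtually $\Z^2$ by Lemma~\ref{lem:hypvertex}. If both are Seifert, then $H_e/K_v$ and $H_e/K_{v'}$ are virtually $\Z$ by Lemma~\ref{lem:conv}. The infinite group $K_v$ maps to $H_e/K_{v'}$ with finite kernel, so it is virtually $\Z$, and again $H_e$ is virtually $\Z^2$. In all cases, if $v$ is Seifert then $H_e/K_v$ is virtually $\Z$, hence so is $K_v$.

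Now $H$ is finitely generated, and splits as a finite graph of groups with finitely generated edge groups. So its vertex groups are finitely generated. For $v$ Seifert, the limit set of $Q_v$ contains $P_v$ and is thus the whole circle. A finitely generated Fuchsian group of the first kind is a lattice.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We first make each $H_v$ act on a model piece $\tilde N_v$. All choices are made on representatives of the $H$-orbits of vertices and edges, and extended equivariantly. Let $B_v$ be the complement, in $\Hy^2$ or $\Hy^3$, of a $Q_v$-invariant family of open horoballs with disjoint closures, one at each parabolic point of $Q_v$. If $v$ is hyperbolic, put $\tilde N_v=B_v$.

If $v$ is Seifert, let $Z\subseteq K_v$ be an infinite cyclic characteristic subgroup of finite index. The group $H_v$ acts on $Z$ through a character $\eta:H_v\to\{\pm1\}$. The quotient $H_v/Z$ is a finite extension of the virtually free group $Q_v$, so it is virtually free. Hence some finite-index subgroup of $\ker\eta$ is the direct product of $Z$ with a free group, and has a homomorphism $\tau$ to $\R$ which is non-zero on $Z$. The transfer of $\tau$ to $H^1(H_v;\R_\eta)$ restricts on $Z$ to a positive multiple of $\tau$. It defines an isometric action of $H_v$ on $\R$, which is proper on $K_v$. Put $\tilde N_v=B_v\times\R$, with the product action.

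In both cases $H_v$ acts properly and cocompactly by isometries on $\tilde N_v$, and the boundary components are Euclidean planes. An edge $e=[v,v']$ determines a boundary plane in each of $\tilde N_v$ and $\tilde N_{v'}$, on which $H_e$ acts properly and cocompactly. The kernel of either action is the largest finite normal subgroup of $H_e$. By Bieberbach's theorem, there is an $H_e$-equivariant affine isomorphism between the two planes. Gluing along these isomorphisms yields a contractible smooth $3$-manifold $\tilde N$, possibly with boundary, on which $H$ acts properly, cocompactly and faithfully.

So $\tilde N/H$ is a good compact orbifold, decomposed into geometric pieces. Such an orbifold is finitely covered by a manifold \cite{MM}, see also \cite{BLP}. After replacing $H$ by a finite-index subgroup, we may therefore assume that $N=\tilde N/H$ is an orientable manifold with fundamental group $H$. It is made of hyperbolic pieces and of Seifert pieces with hyperbolic base, glued along incompressible tori, so it is irreducible. The fibres of adjacent Seifert pieces do not match, by the last assertion of Lemma~\ref{lem:edges}. Hence this is the geometric decomposition of $N$, its Bass--Serre tree is $T$, and $N$ is non-geometric. Passing to a further finite cover, we may assume that $N$ is in standard form.

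It remains to show that $N$ is closed. A boundary component of $\tilde N$ comes from a Seifert vertex $v$ and a parabolic point of $Q_v$ which does not belong to $P_v$. Choose $w$ such that $\Omega_{v,w}$ has positive measure. The coupling $\Omega$ is integrable towards $H$. By Lemma~\ref{lem:retract} applied to $N$, and Lemma~\ref{lem:restrict}, the coupling $\Omega_{v,w}$ is integrable towards $H_v$. Choose a splitting $G_w=F_w\times Z_w$. We apply Proposition~\ref{prop:order} with $F=F_w$, with $F'=Q_v$, with $\Xi=\Omega_{v,w}/K_v$, and with the injections $\varphi_\omega^{-1}$ from $P_w$ to the set of parabolic points of $Q_v$. It shows that these injections are onto. Their image is $P_v$, so $N$ has no boundary.

Finally, the maps $\Phi(\omega)$ are type-preserving bijections of $VT$. So every vertex occurs both as $v$ and as $w$ in some set $\Omega_{v,w}$ of positive measure. The last part of the theorem then follows from Lemma~\ref{lem:hypvertex}.
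\end{proof}

\section{Lack of rigidity without integrability}\label{sec:flex}

We end with the proof of Theorem~\ref{theo:flex}. Let $F=\langle a,b\rangle$ be the fundamental group of the once-punctured torus, and let $\kappa=[a,b]$. Gaboriau \cite{Gab2} proved that $\langle\kappa\rangle$ is a measure free factor of $F$. We need the following form of this fact, which we prove by planar duality, as in \cite{CGMT}.

\begin{lemma}\label{lem:mff}
The groups $F$ and $\hat F=\langle\kappa\rangle*\Z^3$ have free measure-preserving actions on a probability space $(X,\mu)$ which have the same orbits and agree on $\kappa$.
\end{lemma}

\begin{proof}
The Cayley tree of $F$ is dual to a tessellation of $\Hy^2$ by ideal squares, with vertex set $F/\langle\kappa\rangle$. The wired uniform spanning forest of this tree is invariant and mixing, and all its components are one-ended \cite{BLPS}. Let $X$ be the product of this action with a Bernoulli shift. Then $F$ acts freely on $X$, and $\kappa$ is ergodic.

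The sides dual to the edges that are not in the forest form a spanning tree of $F/\langle\kappa\rangle$. Indeed, a cycle would enclose a finite component of the forest. And an edge of the forest cuts off a finite subtree of its component, so the endpoints of the dual side are joined by the other sides of the corresponding ideal polygon.

There are two orbits of sides, represented by $\{\langle\kappa\rangle,u_j\langle\kappa\rangle\}$ for $j=1,2$. Let $A_j\subseteq X$ be the event that the $j$-th one belongs to the spanning tree. At each vertex exactly one edge of the forest points towards the end, so $\mu(A_1)+\mu(A_2)=1$. In every $F$-orbit, the maps $u_j^{-1}|_{A_j}$ connect the $\kappa$-orbits along a tree. Since $\kappa$ is ergodic, we can compose these maps on both sides with partial isomorphisms that preserve $\kappa$-orbits, so that their domains partition $X$, and so do their ranges. This does not change the tree. We obtain a transformation $\psi$ of $X$ such that $\langle\kappa\rangle*\langle\psi\rangle$ acts freely, with the same orbits as $F$. By the theorems of Dye and Ornstein--Weiss \cite{OW}, the orbits of $\psi$ are those of a free action of $\Z^3$.
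\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:flex}]
Let $F_1$ be a second copy of $F$, with peripheral element $z$. Put
\[
G=(F\times\langle z\rangle)*_{\langle\kappa,z\rangle}(F_1\times\langle\kappa\rangle),\qquad
\hat G=(\hat F\times\langle z\rangle)*_{\langle\kappa,z\rangle}(F_1\times\langle\kappa\rangle).
\]
Then $G$ is the fundamental group of a closed graph manifold, while $\hat G$ is finitely presented and contains $\Z^4$.

Let $X$ be as in Lemma~\ref{lem:mff}, and let $c:\hat F\times X\to F$ be the orbit cocycle. Killing $F_1$ defines a retraction $G\to F$, through which $G$ acts on $X$. Let $X'$ be a probability space with a free measure-preserving action of $G$, and let $G$ act diagonally on $X\times X'$. For $f\in\hat F$, put $f\cdot(x,x')=c(f,x)(x,x')$. This is a measure-preserving action of $\hat F$ with the same orbits as $F$. It agrees with the given action on $\kappa$. It commutes with $z$, because $z$ centralizes $F$ and acts trivially on $X$. We thus get an action of $\hat G$ with the same orbits as $G$.

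Finally, $c(f,x)\in\langle\kappa\rangle$ if and only if $f\in\langle\kappa\rangle$. So at every point, a reduced word in the amalgam $\hat G$ acts as a reduced word of the same length in $G$. Hence the action of $\hat G$ is free.
\end{proof}

{\footnotesize
\begin{thebibliography}{CGMT21}

\bibitem[Ada94]{Ada} S.~Adams. Indecomposability of equivalence relations generated by word hyperbolic groups. \emph{Topology} 33 (1994).

\bibitem[AFW15]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton. \emph{$3$-manifold groups}. European Mathematical Society, 2015.

\bibitem[Aus16]{Aus} T.~Austin. Integrable measure equivalence for groups of polynomial growth. With an appendix by L.~Bowen. \emph{Groups Geom. Dyn.} 10 (2016).

\bibitem[BFS13]{BFS} U.~Bader, A.~Furman and R.~Sauer. Integrable measure equivalence and rigidity of hyperbolic lattices. \emph{Invent. Math.} 194 (2013).

\bibitem[BLP05]{BLP} M.~Boileau, B.~Leeb and J.~Porti. Geometrization of $3$-dimensional orbifolds. \emph{Ann. of Math.} 162 (2005).

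\bibitem[BLPS01]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001).

\bibitem[BN08]{BN} J.~Behrstock and W.~Neumann. Quasi-isometric classification of graph manifold groups. \emph{Duke Math. J.} 141 (2008).

\bibitem[CGMT21]{CGMT} C.~Conley, D.~Gaboriau, A.~Marks and R.~Tucker-Drob. One-ended spanning subforests and treeability of groups. arXiv:2104.07431.

\bibitem[CJ94]{CJ} A.~Casson and D.~Jungreis. Convergence groups and Seifert fibered $3$-manifolds. \emph{Invent. Math.} 118 (1994).

\bibitem[DKT25]{DKT} T.~Delabie, J.~Koivisto and R.~Tessera. Measure equivalence and sofic approximations. arXiv:2506.21750.

\bibitem[DT16]{DT} K.~Das and R.~Tessera. Integrable measure equivalence and the central extension of surface groups. \emph{Groups Geom. Dyn.} 10 (2016).

\bibitem[EH24]{EH} A.~Escalier and C.~Horbez. Graph products and measure equivalence: classification, rigidity, and quantitative aspects. arXiv:2401.04635.

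\bibitem[Fur99]{Fur} A.~Furman. Gromov's measure equivalence and rigidity of higher rank lattices. \emph{Ann. of Math.} 150 (1999).

\bibitem[Gab92]{Gabai} D.~Gabai. Convergence groups are Fuchsian groups. \emph{Ann. of Math.} 136 (1992).

\bibitem[Gab02]{Gab1} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 95 (2002).

\bibitem[Gab05]{Gab2} D.~Gaboriau. Examples of groups that are measure equivalent to the free group. \emph{Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem[Gro93]{Gro} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric group theory, Vol.~2}. Cambridge Univ. Press, 1993.

\bibitem[HH23]{HH} C.~Horbez and J.~Huang. Integrable measure equivalence rigidity of right-angled Artin groups via quasi-isometry. arXiv:2309.12147.

\bibitem[HL20]{HL} P.~Ha\"issinsky and C.~Lecuire. Quasi-isometric rigidity of three manifold groups. arXiv:2005.06813.

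\bibitem[Kid10]{Kid1} Y.~Kida. Measure equivalence rigidity of the mapping class group. \emph{Ann. of Math.} 171 (2010).

\bibitem[Kid11]{Kid2} Y.~Kida. Rigidity of amalgamated free products in measure equivalence. \emph{J. Topol.} 4 (2011).

\bibitem[KL97]{KL1} M.~Kapovich and B.~Leeb. Quasi-isometries preserve the geometric decomposition of Haken manifolds. \emph{Invent. Math.} 128 (1997).

\bibitem[KL98]{KL2} M.~Kapovich and B.~Leeb. $3$-manifold groups and nonpositive curvature. \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem[MM89]{MM} D.~McCullough and A.~Miller. Manifold covers of $3$-orbifolds with geometric pieces. \emph{Topology Appl.} 31 (1989).

\bibitem[OW80]{OW} D.~Ornstein and B.~Weiss. Ergodic theory of amenable group actions.~I. The Rohlin lemma. \emph{Bull. Amer. Math. Soc.} 2 (1980).

\bibitem[Pan89]{Pan} P.~Pansu. Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e~$1$. \emph{Rend. Sem. Mat. Univ. Politec. Torino}, special issue (1989).

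\bibitem[Sha00]{Sha} Y.~Shalom. Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group. \emph{Ann. of Math.} 152 (2000).

\bibitem[Tuk88]{Tuk} P.~Tukia. Homeomorphic conjugates of Fuchsian groups. \emph{J. Reine Angew. Math.} 391 (1988).

\bibitem[Zim84]{Zim} R.~Zimmer. \emph{Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}}

\end{document}
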